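\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\one}{\mathbf 1}

\title{Steiner systems in $k$-uniform hypergraphs of large minimum degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A Steiner system $S(r,k,n)$ is a family of $k$-subsets of an $n$-set which covers every $r$-subset exactly once. For $r=1$ it is a perfect matching, and Feige's inequality shows that the normalised vertex-degree threshold for perfect matchings stays bounded away from $1$ as $k$ grows. We prove the corresponding statement for every $r$. If $n$ is large and satisfies the divisibility conditions, then a $k$-uniform hypergraph in which every $r$-set lies in at least $(1-2^{-10r})\binom{n-r}{k-r}$ edges contains an $S(r,k,n)$. The constant does not depend on $k$, and it is best possible up to the factor $10$ in the exponent. The proof rests on an extension of Feige's inequality from sums to arbitrary functions of degree $r$ on product spaces.
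\end{abstract}

\maketitle

\section{Introduction}

Dirac's theorem~\cite{Dirac} implies that a graph of even order $n$ and minimum degree at least $n/2$ has a perfect matching. In a hypergraph one may look for edges which cover each vertex exactly once, or more generally for edges which cover each $r$-set exactly once. The first problem concerns perfect matchings, and the degree conditions which force them are now well understood. This paper is about the second.

A \emph{$k$-graph} $H$ on an $n$-set $V$ is a subset of $\binom Vk$. We write $d_H(S)$ for the number of edges containing $S$, and $\delta_\ell(H)$ for the minimum of $d_H(S)$ over all $\ell$-sets $S$. For $1\le\ell<k$, the minimum $\ell$-degree which forces a perfect matching is asymptotic to
\begin{equation}\label{eq:matching}
 \max\Bigl\{\frac12,\ 1-\Bigl(1-\frac1k\Bigr)^{k-\ell}\Bigr\}\binom{n-\ell}{k-\ell}.
\end{equation}
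R\"odl, Ruci\'nski and Szemer\'edi~\cite{RRS} settled the case $\ell=k-1$ exactly, and Pikhurko~\cite{Pikhurko} proved \eqref{eq:matching} for $\ell\ge k/2$. Small values of $\ell$ were much harder. For $\ell=1$, the classical bound of Daykin and H\"aggkvist~\cite{DH} has the coefficient $1-1/k$, which tends to $1$. Building on~\cite{AFHRRS}, Ferber and Jain~\cite{FJ} obtained a coefficient independent of $k$. They used Feige's inequality~\cite{Feige}: a sum of independent nonnegative random variables with means at most $1$ is smaller than its mean plus $1$ with probability at least an absolute constant. The sharp form of this inequality was proved in 2026~\cite{Fu,NW}. It yields \eqref{eq:matching} in general, as conjectured in~\cite{HPS}; see~\cite{MS}.

For balanced $k$-partite $k$-graphs, the exact vertex-degree threshold was found by Lo and Markstr\"om~\cite{LM} for $k=3$, by Lu, Wang and Yuan~\cite{LWY} for $k=4$, and by Han, Lu, Wang and Yuan~\cite{HLWY} for $k\ge5$.

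\subsection{Steiner systems in $k$-graphs}
Let $k>r\ge1$. A \emph{Steiner system} $S(r,k,n)$ is a $k$-graph on $n$ vertices in which every $r$-set has degree $1$. Every $i$-set with $i\le r$ then has degree
\[
 \lambda_i=\binom{n-i}{r-i}\Big/\binom{k-i}{r-i},
\]
and $n$ is called \emph{admissible} if $\lambda_0,\dots,\lambda_r$ are integers. Keevash~\cite{Keevash} proved that Steiner systems exist for all large admissible $n$. Other proofs were given by Glock, K\"uhn, Lo and Osthus~\cite{GKLO} and by Delcourt and Postle~\cite{DP}.

For such $n$ and $r\le\ell<k$, let $m_\ell(k,r,n)$ be the least $m$ such that every $k$-graph $H$ on $n$ vertices with $\delta_\ell(H)\ge m$ contains an $S(r,k,n)$. By averaging, $\delta_\ell(H)\ge\delta\binom{n-\ell}{k-\ell}$ implies $\delta_r(H)\ge\delta\binom{n-r}{k-r}$. For $\ell<r$, no condition of this form with $\delta<1$ ensures that every $r$-set lies in an edge. Thus the minimum $r$-degree is the weakest meaningful hypothesis, and it plays the role that the vertex degree plays for matchings.

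Lee~\cite{Lee} raised the problem of degree thresholds for designs. For Steiner triple systems he showed that the coefficient lies between $3/4$ and $0.88$, and conjectured that $3/4$ is correct. For later work on triple systems see Zheng~\cite{Zheng} and Delcourt, Lesgourgues and Postle~\cite{DLP}. For general parameters, the methods of~\cite{Keevash,GKLO} tolerate a small proportion of missing $k$-sets, but this proportion depends on $k$. As far as we know, no bound on the minimum $r$-degree threshold with a coefficient below $1$ and independent of $k$ was known for any $r\ge2$.

As in~\cite{LWY}, a central difficulty is the fractional problem. For $r=1$, duality gives weights on the vertices. In the link of a vertex of least weight, one is left with a sum of independent nonnegative variables. For $r\ge2$ the weights lie on $r$-sets, and the terms of the sum are no longer independent.

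\subsection{Extremal constructions and main result}\label{sec:constructions}
Let $n$ be large and admissible. We describe two kinds of obstruction.

\smallskip\noindent\emph{Parity barriers.}
This construction extends the usual one for $r=1$ and that of Lee~\cite{Lee} for triple systems. Take $A_1,\dots,A_r\subseteq V$ such that each cell of their Venn diagram has $2^{-r}n+O(1)$ vertices. Let $H$ consist of the $k$-sets which meet some $A_j$ in an even number of vertices. The vertices that extend a given $(k-1)$-set to a non-edge are those of a single cell. So for $\ell<k$ every $\ell$-set has degree $(1-2^{-r}+o(1))\binom{n-\ell}{k-\ell}$. Every Steiner system $\mathcal S$ on $V$ satisfies
\[
 \sum_{B\in\mathcal S}\prod_{j=1}^r|B\cap A_j|
 =\sum_{(v_1,\dots,v_r)\in A_1\times\dots\times A_r}\lambda_{|\{v_1,\dots,v_r\}|},
\]
and the left side is even if $\mathcal S\subseteq H$. Fix distinct vertices $u_1,\dots,u_r$, and consider the $2^r$ ways of replacing each $A_j$ by $A_j\cup\{u_j\}$ or by $A_j\setminus\{u_j\}$. The resulting right sides add up to $\lambda_r=1$ modulo $2$, so one of them is odd. Hence
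\begin{equation}\label{eq:parity}
 m_\ell(k,r,n)\ge(1-2^{-r}-o(1))\binom{n-\ell}{k-\ell}\qquad(r\le\ell<k).
\end{equation}

\smallskip\noindent\emph{Space barriers.}
Let $w(B)$ be a polynomial of degree at most $r$ in the indicator vector of $B$. Its average over a Steiner system equals its average over $\binom Vk$. If this average is negative, then $\{B:w(B)\ge0\}$ contains no Steiner system.

We first choose $w$ as in Tiet\"av\"ainen's bound on the covering radius~\cite{Tiet}. Label the vertices by $\pm1$ as evenly as possible, and let $s(B)$ be the sum of the labels in $B$ divided by $\sqrt k$. Let $h$ be the Hermite polynomial of degree $\lceil r/2\rceil$ for the standard Gaussian measure. Its largest root is $\xi=(1-o(1))\sqrt{2r}$ as $r\to\infty$. Put $q(s)=h(s)/(s-\xi)$, fix $t<\xi$, and let $w=(t-s)q(s)^2$. Since $q$ is orthogonal to $h$, the Gaussian mean of $w$ is $(t-\xi)\E q^2<0$. Now let $n\to\infty$ and then $k\to\infty$. We find that $\{B:s(B)\le t\}$ contains no Steiner system, while its normalised minimum $r$-degree tends to the Gaussian measure of $(-\infty,t]$. Therefore, for every $\varepsilon>0$,
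\begin{equation}\label{eq:space}
 m_r(k,r,n)\ge\bigl(1-e^{-(1-\varepsilon)r}\bigr)\binom{n-r}{k-r}
 \qquad\text{if }1/n\ll1/k\ll1/r\ll\varepsilon .
\end{equation}

Space barriers already beat \eqref{eq:parity} for $r=2$. Take disjoint sets $A_1,A_2$ of size $\lfloor 3n/(4k)\rfloor$ and a random bipartite graph $\Gamma$ between them with edge probability $0.9$. Let $H$ consist of the $k$-sets $B$ which meet $A_1\cup A_2$ and induce a forest in $\Gamma$. The function
\[
 w(B)=|B\cap(A_1\cup A_2)|-e(\Gamma[B])-1
\]
is nonnegative on $H$. In the same double limit its average tends to $\frac32-0.9\cdot\frac9{16}-1<0$. Put $p_i=e^{-3/4}(3/4)^i/i!$. With high probability, the proportion of non-edges through any pair is asymptotically at most
\[
 p_0^2+(1-p_0-p_1)^2-(1-0.9^4)p_2^2,\qquad 1-p_0-p_1,\qquad (1-p_0)^2-(1-0.9^3)p_1^2,
\]
according as the pair meets none, one or both of $A_1,A_2$. All three numbers are below $0.248$. So $m_2(k,2,n)>0.752\binom{n-2}{k-2}$ whenever $1/n\ll1/k\ll1$.

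\smallskip
Our main result shows that every obstruction must remove an exponentially small, but not smaller, proportion of the $k$-sets through some $r$-set, however large $k$ is.

\begin{theorem}\label{thm:main}
For all $k>r\ge1$ there exists $n_0$ such that the following holds for every admissible $n\ge n_0$. Every $k$-graph $H$ on $n$ vertices with
\[
 \delta_r(H)\ge\bigl(1-2^{-10r}\bigr)\binom{n-r}{k-r}
\]
contains a Steiner system $S(r,k,n)$.
\end{theorem}

Together with \eqref{eq:parity}, this gives $m_\ell(k,r,n)=(1-2^{-\Theta(r)})\binom{n-\ell}{k-\ell}$ for all $r\le\ell<k$ and all large admissible $n$, with absolute implied constants. We do not determine the best base of the exponential. By \eqref{eq:space}, $2^{10}$ cannot be replaced by a number smaller than $e$.

A function on a product space has \emph{degree at most $r$} if it is a sum of functions, each depending on at most $r$ coordinates. All our probability spaces are finite and give positive probability to every point. The following inequality takes the place of Feige's.

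\begin{theorem}\label{thm:feige}
Let $w$ be a nonconstant real function of degree at most $r$ on a product probability space $\Omega_1\times\dots\times\Omega_k$. Then there exist $I\subseteq[k]$ with $|I|\le r$ and $a\in\prod_{i\in I}\Omega_i$ such that
\[
 \PP\bigl(w(x)<\E w\bigm| x_I=a\bigr)\ge 576^{-r}.
\]
\end{theorem}

For $r=1$ this gives Feige's inequality with worse constants. The negative of a product of $r$ indicators of rare events shows that fixing $r-1$ coordinates would not suffice. Without conditioning, bounds which deteriorate with the smallest probability of a point of $\Omega_i$ follow from hypercontractivity. Austrin and H\aa stad~\cite{AH} used such estimates to show that very dense subsets of $[n]^k$ support $r$-wise independent distributions. By Farkas' lemma, Theorem~\ref{thm:feige} gives a version which is independent of both $n$ and $k$: a $k$-partite $k$-graph with classes of size $n$ supports an $r$-wise uniform distribution if every crossing $r$-set has degree at least $(1-2^{-10r})n^{k-r}$.

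The proof also identifies two situations in which the parity barrier gives the correct constant.

\begin{theorem}\label{thm:sharp}
Let $k>r\ge1$ and $1/n\ll\eta\ll\varepsilon,1/k$, with $n$ admissible, and let $\delta\ge1-2^{-r}+\varepsilon$. A $k$-graph $H$ on $n$ vertices contains an $S(r,k,n)$ if either
\begin{enumerate}[label=(\roman*)]
\item every $r$-set has degree $(\delta\pm\eta)\binom{n-r}{k-r}$; or
\item $k$ is sufficiently large in terms of $r$, and $\delta_\ell(H)\ge\delta\binom{n-\ell}{k-\ell}$ for some $\ell$ with $8k/9\le\ell<k$.
\end{enumerate}
In both cases the constant $1-2^{-r}$ is best possible.
\end{theorem}

For example, (i) shows that every family of at most $(2^{-r}-\varepsilon)\binom{n-r}{k-r}$ disjoint Steiner systems can be extended by one more.

We write $a^+=\max\{a,0\}$ and $a^-=(-a)^+$. For an $r$-graph $R$, we let $\Delta(R)$ be the largest degree of an $(r-1)$-set. From now on, constants implicit in $O(\cdot)$ and $\Omega(\cdot)$ depend only on $k$, $r$ and the other fixed constants.

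\subsection*{Organization}
Section~2 proves Theorem~\ref{thm:feige} and uses it to solve the fractional problem in a robust form. Section~3 builds absorbers from edges of $H$, using only a bound on $\delta_r(H)$. Section~4 turns robust fractional solutions into Steiner systems. Section~5 deduces Theorems~\ref{thm:main} and~\ref{thm:sharp}.

\section{Perfect fractional Steiner systems}

For $f:\binom Vr\to\mathbb R$ and $B\in\binom Vk$, put
\[
 \|f\|=\sum_{e}|f(e)|,\qquad w_f(B)=\sum_{e\in\binom Br}f(e).
\]
By Farkas' lemma, $H$ has nonnegative edge weights giving every $r$-set total weight $1$ unless some $f$ with positive sum has $w_f\le0$ on $H$. We need a quantitative form of this condition.

\begin{definition}
A $k$-graph $H$ on $n$ vertices is \emph{$\gamma$-robust} if
\[
 \sum_{B\in H}w_f(B)^+\ge\gamma n^{k-r}\|f\|
 \qquad\text{whenever }\sum_e f(e)\ge0 .
\]
\end{definition}

\begin{theorem}\label{thm:robust}
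For all $k>r\ge1$ there exists $\gamma>0$ such that, for large $n$, a $k$-graph $H$ on $n$ vertices is $\gamma$-robust if either
\begin{enumerate}[label=(\alph*)]
\item $\delta_r(H)\ge(1-2^{-10r})\binom{n-r}{k-r}$; or
\item $k$ is sufficiently large in terms of $r$, and $\delta_\ell(H)\ge(1-2^{-r})\binom{n-\ell}{k-\ell}$ for some $\ell$ with $8k/9\le\ell<k$.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{lem:key}
Let $r\ge1$, and let $w$ have degree at most $r$ on $\Omega_1\times\dots\times\Omega_k$. Let $N$ be an event such that $\PP(N\mid x_I=a)\le c$ for all $I$ with $|I|\le r$ and all $a$. Then
\[
 \E\bigl[|w|\one_N\bigr]\le\tfrac12\,24^r\sqrt c\;\E|w| .
\]
\end{lemma}

The hypothesis on $N$ is the globalness condition of Keevash, Lifshitz, Long and Minzer~\cite{KLLM}. It is essential here that the norm is the $L_1$ norm and that nothing is assumed about $w$ apart from its degree.

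Theorem~\ref{thm:feige} follows at once. Apply the lemma to $w-\E w$ and $N=\{w<\E w\}$, which carries exactly half of $\E|w-\E w|$. This gives $24^r\sqrt c\ge1$. We next deduce Theorem~\ref{thm:robust}, and prove the lemma afterwards. Below, $\tau_r$ denotes the Chebyshev polynomial, so $\tau_r(\cos\theta)=\cos r\theta$.

\subsection{Proof of Theorem~\ref{thm:robust}}
On a set of $k+r$ points, the inclusion matrix of $r$-sets against $k$-sets is invertible~\cite{Gottlieb}. So on such a set the sum of $|w_f|$ is at least a constant times the sum of $|f|$. Adding over all $(k+r)$-subsets of $V$, we obtain $\kappa=\kappa(k,r)>0$ such that
\begin{equation}\label{eq:kappa}
 \sum_{B\in\binom Vk}|w_f(B)|\ge\kappa n^{k-r}\|f\|\qquad\text{for all }f .
\end{equation}

Let $\sum_e f(e)\ge0$. Regard $f$ as a symmetric function on $V^r$ which vanishes on tuples with a repeated entry. Give $V^k$ the uniform measure, and put $w(x)=\sum_{|I|=r}f(x_I)$. Then $\E w\ge0$, so $\E w^-\le\E w^+$ and $\E|w|\le2\E w^+$. Let $N$ be the set of tuples whose entries are distinct and form a non-edge of $H$. We claim that
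\begin{equation}\label{eq:threequarters}
 \E[w^+\one_N]\le\tfrac34\E w^+ .
\end{equation}

In case (a), Lemma~\ref{lem:key} applies with $c=2^{-10r}$. It gives $\E[|w|\one_N]\le\frac12(24/32)^r\E|w|\le\frac38\E|w|$, which implies \eqref{eq:threequarters}.

In case (b), let $P_j$ be the average of the operators $\E[\,\cdot\mid x_J]$ over $J\in\binom{[k]}j$. It is self-adjoint. For $I'\subseteq I$, the probability that $J\cap I=I'$ is a polynomial in $j$ of degree at most $|I|$. Hence $P_jw$ is a polynomial in $j$ of degree at most $r$. Let $j_i=\lfloor\frac{4k}9(1-\cos\frac{i\pi}r)\rfloor$ for $0\le i\le r$. For large $k$ these are distinct integers in $[0,\ell]$, and Lagrange interpolation gives
\[
 w=P_kw=\sum_{i=0}^r a_iP_{j_i}w .
\]
The coefficients $a_i$ alternate in sign, as do the values $\pm1$ of $\tau_r$ at the points $-\cos(i\pi/r)$. So as $k\to\infty$,
\[
 \sum_i|a_i|\to\tau_r(5/4)=\tfrac12(2^r+2^{-r})<\tfrac34\,2^r .
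\]
Let $N'=N\cap\{w>0\}$. The degree condition gives $0\le P_{j_i}\one_{N'}\le2^{-r}$. Thus for large $k$,
\[
 \E[w^+\one_N]=\sum_ia_i\,\E[wP_{j_i}\one_{N'}]\le2^{-r}\sum_i|a_i|\,\E w^+\le\tfrac34\E w^+ .
\]

By \eqref{eq:threequarters}, we have $\E[w^+(1-\one_N)]\ge\frac18\E|w|$. The sum of $|w|$ over tuples with a repeated entry is $O(n^{k-r-1})\|f\|$. Therefore
\[
 \sum_{B\in H}w_f(B)^+\ge\frac18\sum_{B\in\binom Vk}|w_f(B)|-O(n^{k-r-1})\|f\| ,
\]
and \eqref{eq:kappa} shows that $H$ is $(\kappa/9)$-robust. \qed

\subsection{A half-resampling operation}
We first treat square roots of sums of nonnegative local functions. Such expressions also occur in the Johnson--Schechtman inequalities for $U$-statistics~\cite{Rzeszut}.

\begin{lemma}\label{lem:square}
Let $z=(z_1,\dots,z_k)$ have independent coordinates, and let
\[
 \Phi(z)=\Bigl(\sum_{|I|\le r}h_I(z_I)\Bigr)^{1/2},\qquad\text{where }h_I\ge0 .
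\]
Let $\nu\ge0$ satisfy $\E[\nu\mid z_I]\le c$ whenever $|I|\le r$. Then $\E[\sqrt\nu\,\Phi]\le\sqrt{2^rc}\;\E\Phi$.
\end{lemma}

\begin{proof}
Put $\Phi_I=\E[\Phi\mid z_I]$ and $\Phi^*=\max_{|I|\le r}\Phi_I$. We first show that
\begin{equation}\label{eq:maximal}
 \E\Phi^*\le2^r\E\Phi .
\end{equation}
Let $z'$ be an independent copy of $z$, and let $K$ be an independent uniformly random subset of $[k]$. Let $z''$ agree with $z$ on $K$ and with $z'$ elsewhere. Then $z''$ has the same law as $z$.

Choose $I=I(z)$ with $\Phi_I(z)=\Phi^*(z)$. Let $v$ agree with $z$ on $I$ and with $z'$ elsewhere, so that $\E_{z'}\Phi(v)=\Phi^*(z)$. Fix $z$ and $z'$, and put
\[
 Z=\sum_{|J|\le r}h_J(v_J)\,\one[K\cap J=I\cap J].
\]
Each indicator has expectation at least $2^{-r}$, and when it equals $1$ we have $v_J=z''_J$. Hence $Z\le\min\{\Phi(v)^2,\Phi(z'')^2\}\le\Phi(v)\Phi(z'')$, and
\[
 2^{-r}\Phi(v)^2\le\E_KZ\le\Phi(v)\,\E_K\Phi(z'').
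\]
Thus $\Phi(v)\le2^r\E_K\Phi(z'')$. Averaging over $z$ and $z'$ proves \eqref{eq:maximal}.

In the rest of the proof, a quotient with numerator $0$ is read as $0$. If $h_I(z_I)>0$, then $\Phi>0$ for all values of the other coordinates, and Jensen's inequality gives $1/\Phi_I\le\E[1/\Phi\mid z_I]$. Since $h_I/\Phi_I$ depends only on $z_I$, it follows that
\[
 \E\Bigl[\nu\sum_I\frac{h_I}{\Phi_I}\Bigr]\le c\sum_I\E\frac{h_I}{\Phi_I}\le c\sum_I\E\frac{h_I}{\Phi}=c\,\E\Phi .
\]
Finally, $\Phi^2\le\Phi^*\sum_Ih_I/\Phi_I$. By the Cauchy--Schwarz inequality and \eqref{eq:maximal},
\[
 \E[\sqrt\nu\,\Phi]\le(\E\Phi^*)^{1/2}(c\,\E\Phi)^{1/2}\le\sqrt{2^rc}\;\E\Phi .\qedhere
\]
\end{proof}

\subsection{Proof of Lemma~\ref{lem:key}}
We compare $w$ with a square function by symmetrisation, an idea which goes back to Bourgain~\cite{Bourgain}. Let $x,y$ be independent random points of the product space, and put $z_i=(x_i,y_i)$. For $s\in\mathbb R$ and a function $\phi$ on $\Omega_i$, define
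\[
 R_s\phi(z_i)=s\,\E\phi+s\,\phi(x_i)+(1-2s)\,\phi(y_i).
\]
Let $u_s(z)$ be obtained by applying $R_s$ to $w$ in every coordinate. Since $R_s$ fixes constants, $u_s$ is a polynomial in $s$ of degree at most $r$.

For $0\le s\le1/2$ we have $u_s(z)=\E[w(x')\mid z]$, where each $x_i'$ is independently a fresh sample, $x_i$ or $y_i$, with probabilities $s$, $s$ and $1-2s$. So $\E|u_s|\le\E|w|$ in this range. A real polynomial of degree at most $r$ which is bounded by $1$ in absolute value on $[0,1/2]$ is at most $\tau_r(3)\le\frac126^r$ at $s=1$. Put $u=u_1$, and apply this fact to $s\mapsto\E[u_s\operatorname{sgn}u]$. We obtain
\begin{equation}\label{eq:u}
 \E|u|\le\tfrac12\,6^r\,\E|w| .
\end{equation}

Now $R_1\phi=\E\phi+(\phi(x_i)-\phi(y_i))$. This has two consequences. First, $\E[u\mid x]=w(x)$. Second,
\[
 u(z)=\sum_{|I|\le r}g_I(z_I),
\]
where $g_I$ is obtained from $w$ by taking differences in the coordinates in $I$ and expectations in the others. The terms with $|I|>r$ vanish because $w$ has degree at most $r$.

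For $\sigma\in\{\pm1\}^k$, let $z^\sigma=(x^\sigma,y^\sigma)$ be obtained by exchanging $x_i$ and $y_i$ whenever $\sigma_i=-1$. Then $z^\sigma$ has the same law as $z$, and
\[
 u(z^\sigma)=\sum_{|I|\le r}g_I(z_I)\prod_{i\in I}\sigma_i .
\]
Let $\sigma$ be uniform, and put $\Phi(z)^2=\E_\sigma u(z^\sigma)^2=\sum_Ig_I(z_I)^2$. Every polynomial $p$ of degree at most $r$ on $\{\pm1\}^k$ satisfies $\|p\|_2\le e^r\|p\|_1$ \cite[Theorem~9.22]{ODonnell}. Hence
\begin{equation}\label{eq:Phi}
 \E\Phi\le e^r\,\E|u| .
\end{equation}

Let $\nu(z)=\PP_\sigma(x^\sigma\in N)$. Once $\sigma$ and $z_I$ are fixed, so is $x^\sigma_I$, while the other coordinates of $x^\sigma$ keep their product law. So $\E[\nu\mid z_I]\le c$ for $|I|\le r$. The Cauchy--Schwarz inequality in $\sigma$ and Lemma~\ref{lem:square} now give
\[
 \E[|w|\one_N]\le\E[|u(z)|\one_N(x)]
 =\E_z\E_\sigma[|u(z^\sigma)|\one_N(x^\sigma)]
 \le\E[\sqrt\nu\,\Phi]\le\sqrt{2^rc}\;\E\Phi .
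\]
The lemma follows from \eqref{eq:u} and \eqref{eq:Phi}, since $\sqrt2\,e<4$. \qed

\section{Absorbers in dense hypergraphs}

In this section we assume that
\begin{equation}\label{eq:deg}
 \delta_r(H)\ge(1-2^{-r}+\varepsilon)\binom{n-r}{k-r}.
\end{equation}
A family of $k$-sets \emph{decomposes} an $r$-graph $L$ if their sets of $r$-subsets partition $L$. We call $L$ \emph{divisible} if $\binom{k-i}{r-i}$ divides the degree of every $i$-set, for $0\le i<r$. We use the following case of the refined omni-absorber theorem.

\begin{theorem}[Delcourt and Postle, {\cite[Theorem 1.7]{DP}}]\label{thm:omni}
For $k>r\ge1$ there exists $C\ge1$ such that the following holds for large $n$. Let $R$ be an $r$-graph on $n$ vertices with $\Delta(R)\le n/C$. Then there exist an $r$-graph $A_0$ on the same vertices, disjoint from $R$, and a family $\mathcal F$ of $k$-sets spanning cliques of $R\cup A_0$, such that
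\begin{enumerate}[label=(\roman*)]
\item $\Delta(A_0)\le C\max\{\Delta(R),n^{1-1/r}\log n\}$;
\item every $r$-set lies in at most $C$ members of $\mathcal F$;
\item for every divisible $L\subseteq R$, some subfamily of $\mathcal F$ decomposes $A_0\cup L$.
\end{enumerate}
\end{theorem}

The members of $\mathcal F$ need not be edges of $H$. Following the use of boosters in~\cite{DKP,DP}, we attach a gadget to each of them. The gadget grows with $k$, so it cannot be found in $H$ by a union bound. We build it by induction on $r$.

An \emph{$r$-trade} is a $k$-graph whose edges, called \emph{blocks}, carry signs, such that every $r$-set lies either in no block or in exactly two blocks, of opposite signs. It is \emph{orthogonal} if distinct blocks share at most $r$ vertices. It is \emph{rooted} if a positive block has been selected as its root. Suppose that the vertex sets of two $r$-trades meet precisely in a common block, which has opposite signs in them. Then their union with this block deleted is again an $r$-trade. We call this operation \emph{gluing}.

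For a trade $T$ with root $X$, define a $k$-graph $\widehat T$ as follows. Delete the block $X$, keeping its vertices. For every other block $D$ and every $x\in D\cap X$, add a new vertex $x_D$. Then add all $k$-sets obtained from $D$ by replacing some of the vertices $x\in D\cap X$ by $x_D$.

\begin{lemma}\label{lem:trade}
For all $k>r\ge0$ there exists an orthogonal rooted $r$-trade $T$ with the following property. If $\varepsilon>0$ is fixed, $n$ is large and $H$ satisfies \eqref{eq:deg}, then every injection of the root into $V$ extends to $\Omega(n^{|V(\widehat T)|-k})$ embeddings of $\widehat T$ in $H$.
\end{lemma}

\begin{proof}
For $r=0$, take two disjoint blocks of opposite signs. Condition \eqref{eq:deg} says that $|H|\ge\varepsilon\binom nk$, which suffices. Now let $r\ge1$, and let $W$ be the trade for the parameters $k-1$ and $r-1$.

\smallskip\noindent\emph{Step 1: a trade $T'$.}
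Take disjoint sets $X=\{x_1,\dots,x_k\}$ and $Y=\{y_1,\dots,y_k\}$. For $0\le i\le k$, put $B_i=\{y_1,\dots,y_i,x_{i+1},\dots,x_k\}$. For $i\in[k]$, let $W_i$ be a copy of $W$ with root $B_{i-1}\cap B_i$ whose other vertices are new. For each block $E$ of $W_i$, form the block $E\cup\{x_i\}$ with the sign of $E$, and the block $E\cup\{y_i\}$ with the opposite sign. Call the result $T_i$.

Then $T_i$ is an $r$-trade. For an $r$-set containing exactly one of $x_i,y_i$, the condition holds because $W_i$ is an $(r-1)$-trade. An $r$-set containing both lies in no block. An $r$-set containing neither lies in at most one block $E$ of $W_i$, by orthogonality. If it does, it lies in precisely the two blocks formed from $E$.

In $T_i$ the block $B_{i-1}$ is positive and $B_i$ is negative. For $i\ge2$, the vertex set of $T_i$ meets that of $T_1\cup\dots\cup T_{i-1}$ exactly in $B_{i-1}$. Gluing $T_1,\dots,T_k$ in turn therefore gives an $r$-trade $T'$ with root $X$. Its other blocks are $Y$ and the sets $E\cup\{x_i\}$ and $E\cup\{y_i\}$, where $E$ is a non-root block of $W_i$.

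\smallskip\noindent\emph{Step 2: making the trade orthogonal.}
We define a $k$-partite trade $Q$. It has one block for each $g\in\{0,1\}^{\binom{[k]}r}$. This block has sign $(-1)^{\sum_Ig_I}$, and its vertex in class $i$ is $(i,(g_I)_{I\not\ni i})$. Distinct blocks $g,g'$ share their vertices in exactly the classes in $\bigcap\{I:g_I\ne g_I'\}$. This set has at most $r$ elements, and it equals an $r$-set $I$ if and only if $g$ and $g'$ differ only at $I$. So $Q$ is an orthogonal $r$-trade.

Along each non-root block $D$ of $T'$, glue a copy $Q_D$ of $Q$ whose other vertices are new. Let $T$ be the resulting $r$-trade, with root $X$. Every block of $Q_D$ other than $D$ meets $V(T')$ in at most $r$ vertices. Hence $T$ is orthogonal.

\smallskip\noindent\emph{Step 3: embedding a smaller $k$-graph.}
Let $F$ be the $k$-graph whose edges are $Y$ and all sets $E\cup\{x_i\}$ and $E\cup\{y_i\}$ with $i\in[k]$ and $E\in\widehat W_i$. Fix an injection of $X$ into $V$. There are $\Omega(n^k)$ ways to map $Y$ to an edge of $H$ disjoint from the image of $X$.

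For distinct $a,b\in V$, let $H_{ab}$ be the $(k-1)$-graph on $V\setminus\{a,b\}$ of all sets $E$ with $E\cup\{a\},E\cup\{b\}\in H$. By \eqref{eq:deg},
\begin{align*}
 \delta_{r-1}(H_{ab})&\ge\binom{n-r-1}{k-r}-2(2^{-r}-\varepsilon)\binom{n-r}{k-r}\\
 &\ge(1-2^{-(r-1)}+\varepsilon)\binom{n-r-1}{k-r}.
\end{align*}
For each $i$, apply the induction hypothesis to embed $\widehat W_i$ in $H_{ab}$, where $a,b$ are the images of $x_i,y_i$. Combining these embeddings gives $\Omega(n^s)$ maps, where $s=|V(F)|-k$. Only $O(n^{s-1})$ of them fail to be injective. So $F$ has $\Omega(n^s)$ embeddings extending the given injection.

\smallskip\noindent\emph{Step 4: passing to a blow-up.}
Fix a non-root block $D$ of $T'$. For each $v\in D$ we define $v^*\in V(F)\setminus X$. If $v\notin X$, let $v^*=v$. Otherwise $D$ is $E\cup\{x_i\}$ or $E\cup\{y_i\}$ for a non-root block $E$ of $W_i$. In this case let $v^*=y_i$ if $v=x_i$, and let $v^*$ be the vertex $v_E$ of $\widehat W_i$ if $v\in E$. Replacing any of the vertices $v\in D$ by $v^*$ gives an edge of $F$.

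Map each vertex of $Q_D$ outside $D$ to $v^*$, where $v$ is the vertex of $D$ in the same class. For each block $D'\ne D$ of $Q_D$, map each added vertex $x_{D'}$ of $\widehat T$ to $x^*$. Do this for all $D$, and fix the vertices of $T'$. We obtain a map which sends edges of $\widehat T$ to edges of $F$, and sends no vertex outside $X$ into $X$. So for some constant $t$, the $k$-graph $\widehat T$ is contained in the blow-up of $F$ in which every vertex outside $X$ is replaced by $t$ copies.

The embeddings from Step~3 form a subset of $V^s$ of density $\Omega(1)$. Apply Jensen's inequality in each coordinate in turn, as in~\cite{Erdos}. There are $\Omega(n^{st})$ ways to choose $t$ values for each coordinate so that all $t^s$ combinations lie in this subset. All but $O(n^{st-1})$ of these choices use distinct values, and so embed the blow-up. Restricting them to $\widehat T$ proves the lemma.
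\end{proof}

Fix this trade $T$, and let $v=|V(T)|-k$. Call an injection $\phi:V(T)\to V$ \emph{good for $B$} if it maps the root onto $B$ in a prescribed order and maps every other block to an edge of $H$. By Lemma~\ref{lem:trade}, there is $\beta=\beta(k,r,\varepsilon)>0$ such that, under \eqref{eq:deg},
\begin{equation}\label{eq:good}
 \text{every }B\in\tbinom Vk\text{ has at least }\beta n^v\text{ good maps.}
\end{equation}

\begin{lemma}\label{lem:absorb}
Let $k>r\ge1$ and $1/n\ll p\ll\eta,\varepsilon,1/k$. Let $H$ satisfy \eqref{eq:deg}, and let $R$ be an $r$-graph on $V$ with $\Delta(R)\le2pn$. Then there exists an $r$-graph $A$ disjoint from $R$, with $\Delta(R\cup A)\le\eta n$, such that for every divisible $L\subseteq R$ some subfamily of $H$ decomposes $A\cup L$.
\end{lemma}

\begin{proof}
Let $\Lambda$ be the set of $r$-sets which lie in a block of $T$ but not in the root. We may assume that $\eta\le\beta/(2|\Lambda|)$. Take $A_0$ and $\mathcal F$ from Theorem~\ref{thm:omni}, and put $\rho=2C(C+1)p$. Then $\Delta(R\cup A_0)\le\rho n$. Moreover, for $j\le r-1$, every $j$-set lies in at most $\rho n^{r-j}$ members of $\mathcal F$.

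We choose a good map $\phi_B$ for each $B\in\mathcal F$ in turn. Let $U$ be the union of $R\cup A_0$ and the sets $\phi_{B'}(\Lambda)$ chosen so far, and stop if $\Delta(U)>\eta n$. Every member of $\Lambda$ has a vertex outside the root. So if we have not stopped, at most $|\Lambda|\eta n^v$ good maps for $B$ send a member of $\Lambda$ into $U$. Choose $\phi_B$ uniformly from the other good maps, of which there are at least $\beta n^v/2$.

Fix an $(r-1)$-set $S$. If $|S\cap B|=j$, then, given any history, the image of $\phi_B$ contains $S$ with probability at most $(2/\beta)(v/n)^{r-1-j}$. The sum of these bounds over $B\in\mathcal F$ is at most $\mu=2^rv^r\rho n/\beta$. By stochastic domination, Chernoff's bound and a union bound, with high probability every $S$ lies in at most $2\mu$ images. In that case $\Delta(U)\le\rho n+2\mu|\Lambda|\le\eta n$ throughout, so the process does not stop early.

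Let $A=A_0\cup\bigcup_{B\in\mathcal F}\phi_B(\Lambda)$. Given a divisible $L\subseteq R$, let $\mathcal F_L\subseteq\mathcal F$ decompose $A_0\cup L$. For $B\in\mathcal F_L$, the images of the negative blocks of $T$ decompose $\phi_B(\Lambda)\cup\binom Br$. For $B\in\mathcal F\setminus\mathcal F_L$, the images of the positive non-root blocks decompose $\phi_B(\Lambda)$. All these images are edges of $H$, and together they decompose $A\cup L$.
\end{proof}

\section{Steiner systems in robust hypergraphs}

We use the following form of the R\"odl nibble, which appears in~\cite[Section~2.2]{DP} under the name ``nibble with reserves''.

\begin{theorem}[Delcourt and Postle, \cite{DPnibble}]\label{thm:nibble}
For every integer $h\ge2$ and every $\theta\in(0,1)$ there exists $\alpha>0$ such that the following holds for all large $D$. Let $P,P'$ be disjoint sets. Let $G_1$ be an $h$-graph on $P$, and let $G_2$ be an $h$-graph on $P\cup P'$ in which every edge has exactly one vertex in $P$. Suppose that
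\begin{enumerate}[label=(\roman*)]
\item every pair of vertices lies in at most $D^{1-\theta}$ edges of $G_1\cup G_2$;
\item every vertex of $P$ has degree between $(1-D^{-\theta})D$ and $D$ in $G_1$, and degree at least $D^{1-\alpha}$ in $G_2$;
\item every vertex of $P'$ has degree at most $D$ in $G_2$.
\end{enumerate}
Then $G_1\cup G_2$ has a matching which covers $P$.
\end{theorem}

Robustness gives fractional solutions with small weights, even after a sparse set of $r$-sets has been removed.

\begin{lemma}\label{lem:fractional}
Let $H$ be $\gamma$-robust, and let $U$ be an $r$-graph on $V$ with $\Delta(U)\le\gamma n/(2\binom kr)$. Let $H'$ consist of the edges of $H$ which contain no edge of $U$. Then there exists $\psi:H'\to[0,2n^{r-k}/\gamma]$ such that $\sum_{B\supseteq e}\psi(B)=1$ for every $r$-set $e\notin U$.
\end{lemma}

\begin{proof}
As $\psi$ ranges over all functions with values in this interval, the vectors $(\sum_{B\supseteq e}\psi(B))_{e\notin U}$ form a compact convex set. Suppose that it misses the all-ones vector. Then a separating hyperplane gives $f$, vanishing on $U$, with
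\[
 \sum_ef(e)>\frac{2n^{r-k}}\gamma\sum_{B\in H'}w_f(B)^+ .
\]
In particular, $\sum_ef(e)>0$. Every $e\notin U$ lies in at most $\binom kr\Delta(U)n^{k-r-1}\le\gamma n^{k-r}/2$ sets of size $k$ which contain an edge of $U$. Hence
\[
 \sum_{B\in H'}w_f(B)^+\ge\gamma n^{k-r}\|f\|-\tfrac12\gamma n^{k-r}\|f\| .
\]
The two inequalities give $\sum_ef(e)>\|f\|$, a contradiction.
\end{proof}

\begin{theorem}\label{thm:criterion}
Let $k>r\ge1$ and $\varepsilon,\gamma\in(0,1)$, and let $n$ be large and admissible. If a $k$-graph $H$ on $n$ vertices is $\gamma$-robust and satisfies \eqref{eq:deg}, then it contains an $S(r,k,n)$.
\end{theorem}

\begin{proof}
Put $h=\binom kr$ and $\eta=\gamma/(2h)$, and choose $1/n\ll p\ll\eta,\varepsilon$. Let $R$ contain each $r$-set independently with probability $p$. With high probability $\Delta(R)\le2pn$.

For an $r$-set $e$, count the edges $B\in H$ containing $e$ whose other $r$-subsets all lie in $R$. This count has mean $p^{h-1}d_H(e)$. For each $j\ge1$ there are $O(n^j)$ sets $e'\in\binom Vr$ with $|e'\setminus e|=j$, and each of them affects the count by at most $n^{k-r-j}$. By McDiarmid's inequality, the count is at least half its mean with probability $1-\exp(-\Omega(n))$. So we may fix $R$ such that $\Delta(R)\le2pn$ and the count is $\Omega(n^{k-r})$ for every $e$.

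Take $A$ from Lemma~\ref{lem:absorb}, and apply Lemma~\ref{lem:fractional} with $U=R\cup A$ to obtain $H'$ and $\psi$. Put $P=\binom Vr\setminus U$ and $d=\gamma n^{k-r}/2$. Let $H_1$ contain each $B\in H'$ independently with probability $d\psi(B)\le1$. Among the edges of $H$ with one $r$-subset in $P$ and all others in $R$, let $H_2$ contain each independently with probability $\gamma/4$. By Chernoff's bound, we may assume that
\begin{itemize}
\item every $e\in P$ lies in $d\pm d^{2/3}$ edges of $H_1$ and in $\Omega(n^{k-r})$ edges of $H_2$;
\item every $e\in R$ lies in at most $d$ edges of $H_2$.
\end{itemize}

Let $G_i=\{\binom Br:B\in H_i\}$. Two distinct $r$-sets lie together in at most $n^{k-r-1}$ sets of size $k$. So Theorem~\ref{thm:nibble} applies with $P'=R$, $D=d+d^{2/3}$ and $\theta=1/(4k)$. It gives a family $M_1\subseteq H$ which decomposes $P\cup(R\setminus L)$ for some $L\subseteq R$.

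The complete $r$-graph on $V$ is the disjoint union of $P\cup(R\setminus L)$, $A$ and $L$. It is divisible, since $n$ is admissible. The first two parts have decompositions, where for $A$ we use Lemma~\ref{lem:absorb} with the empty $r$-graph. Hence $L$ is divisible, and some $M_2\subseteq H$ decomposes $A\cup L$. Then $M_1\cup M_2$ is the required Steiner system.
\end{proof}

\section{Proofs of Theorems~\ref{thm:main} and~\ref{thm:sharp}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The $k$-graph $H$ satisfies \eqref{eq:deg} with $\varepsilon=2^{-r-1}$. By Theorem~\ref{thm:robust}(a), it is $\gamma$-robust for some $\gamma=\gamma(k,r)>0$. So Theorem~\ref{thm:criterion} gives a Steiner system in $H$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
The parity barrier of Section~\ref{sec:constructions} shows that the constant cannot be lowered in either case. In both cases $H$ satisfies \eqref{eq:deg} with $\varepsilon/2$ in place of $\varepsilon$. By Theorem~\ref{thm:criterion}, it remains to check robustness. In case (ii) this is Theorem~\ref{thm:robust}(b).

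For (i), let $\sum_ef(e)\ge0$. The signed sum of $w_f$ over the blocks of any copy of $T$ is zero. So if $\phi$ is good for $B$, then $|w_f(B)|\le\sum_D|w_f(\phi(D))|$, where $D$ runs over the non-root blocks of $T$. We add this inequality over all $B$ and all good maps. At most $k!\,n^v$ injections send a given block to a given edge of $H$. Hence \eqref{eq:good} and \eqref{eq:kappa} give
\[
 \sum_{B\in H}|w_f(B)|\ge\frac{\beta}{k!\,|T|}\sum_{B\in\binom Vk}|w_f(B)|\ge\kappa'n^{k-r}\|f\|,
\]
where $\kappa'>0$ depends only on $k$, $r$ and $\varepsilon$. On the other hand,
\[
 \sum_{B\in H}w_f(B)=\sum_ef(e)\,d_H(e)\ge-\eta n^{k-r}\|f\| .
\]
Since $2a^+=|a|+a$ and $\eta\le\kappa'/2$, the $k$-graph $H$ is $(\kappa'/4)$-robust.
\end{proof}

\end{document}
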